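\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\mc}{\mathcal}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\pl}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\spf}{\operatorname{sf}}

\begin{document}
\title{Accumulation of resonances on strictly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a metric of Bergman type on a strictly pseudoconvex domain of complex dimension $N\geq2$, the meromorphic continuation of the resolvent $(\Delta-s(N-s))^{-1}$ due to Epstein, Melrose and Mendoza leaves out the points $s=0,-1,-2,\dots$ We prove that $0$ is at worst a pole of finite rank, and that the resolvent is meromorphic in the whole plane exactly when the holomorphic sectional curvature is constant to infinite order at the boundary. In all other cases resonances accumulate at a negative integer. They accumulate at $-2$ whenever the boundary is not spherical, and for $N\geq 3$ they then obey a Weyl law involving the Chern--Moser tensor. We end with examples where the accumulating resonances are explicit.
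\end{abstract}
\maketitle

\section{Introduction and statement of the results}

This article determines whether the resolvent
\[R(s):=(\Delta-s(N-s))^{-1}\]
of a metric of Bergman type continues meromorphically through the points $0,-1,-2,\dots$ Its continuation was constructed by Epstein, Melrose and Mendoza \cite{EMM} and refined by Guillarmou and S\'a Barreto \cite{GSB}. Both works exclude these points, which are the poles of the resolvent of the ball. Melrose \cite{Me} raised the question of the poles of the scattering operator, and Hislop, Perry and Tang \cite{HPT} record the same points as possible singularities. For convex cocompact quotients of the ball, scattering theory in the whole plane is due to Bunke and Olbrich \cite{BO}; see also Cunningham \cite{Cu}, who uses Quan's version of Vasy's method. We know of no result at these points in variable curvature.

The corresponding question on real asymptotically hyperbolic manifolds was settled by Guillarmou \cite{Gu}: the resolvent is finite-meromorphic in $\cc$ if and only if the metric is even, and resonances may accumulate otherwise. His idea is to read the behaviour at an exceptional point from the residue of the scattering operator at the reflected point, which is a differential operator \cite{GZ}, and to invert by the functional equation. It was used in \cite{GSB} to produce essential singularities at quarter-integers for non-even asymptotically complex hyperbolic metrics. Metrics of Bergman type are always even, so that obstruction is absent here. We apply the same idea at the negative integers and find an obstruction of another kind, which comes from the curvature.\\

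Let $X$ be a relatively compact domain, with smooth strictly pseudoconvex boundary $M$, in a complex manifold of dimension $N=n+1\geq2$. Let $\rho$ be a smooth defining function, positive in $X$. A Riemannian metric on $X$ is \textsl{of Bergman type} if near $M$ it equals $4g_{i\bar j}dz^id\bar z^j$ with
\[g_{i\bar j}=-\pl_i\pl_{\bar j}\log\rho .\]
Its Laplacian is $\Delta=-g^{i\bar j}\pl_i\pl_{\bar j}$ near $M$, and $R(s)$ is defined on $L^2(X)$ for $\Re s>N/2$, apart from finitely many poles in $(N/2,N)$. A meromorphic family is \textsl{finite-meromorphic} if its polar coefficients have finite rank. Our starting point is the following.

\begin{theo}[\cite{EMM,GSB}]\label{emm}
$R(s):C_c^\infty(X)\to\mc D'(X)$ has a finite-meromorphic extension to $\cc\setminus(-\nn_0)$.
\end{theo}

Its poles are the \textsl{resonances}. We count them with their Gohberg--Sigal multiplicity \cite{GS} as poles of the scattering operator. The deviation of the curvature tensor from that of the ball is
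\[E_{i\bar jk\bar l}:={\rm Rm}_{i\bar jk\bar l}+g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j}.\]
We shall see that $|E|_g^2$ is smooth up to $M$ and is $O(\rho^2)$.

\begin{defi}
The order of $g$ is the largest $p\in\{1,\frac32,2,\dots,\infty\}$ such that $|E|^2_g=O(\rho^{2p})$.
\end{defi}

Thus $p=\infty$ means that the holomorphic sectional curvature is $-1+O(\rho^\infty)$.

\begin{theo}\label{main}
For a metric of Bergman type, $R(s)$ is finite-meromorphic near $s=0$, and the following assertions are equivalent:\\
(1) $R(s)$ extends finite-meromorphically to $\cc$.\\
(2) $R(s)$ extends meromorphically to $\cc$.\\
(3) The resonances have no accumulation point in $\cc$.\\
(4) $p=\infty$.\\
More precisely, if $p<3$ then $-1$ or $-2$ is a limit of resonances. If $3\leq p<\infty$, then $-m$ is a limit of real resonances for every large even integer $m$.
\end{theo}

The CR geometry of the boundary alone can force accumulation. Recall that $M$ is \textsl{spherical} if it is locally CR equivalent to the sphere.

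\begin{theo}\label{sph}
If $M$ is not spherical, then $-2$ is a limit of resonances for every metric of Bergman type on $X$. If moreover $N\geq3$, there is $C>0$ such that, for small fixed $r_0$,
\[\#\{\textrm{resonances with } r<|s+2|<r_0\}\sim Cr^{-N},\qquad r\to0.\]
When the Ricci contraction of $E$ has norm $o(\rho)$, for instance when $\rho$ is Fefferman's approximate solution of the Monge--Amp\`ere equation, $C$ is the CR invariant
\[C=C_N\int_M\tr|\mc W|^N\,\theta\wedge(d\theta)^n .\]
Here $\theta$ is a contact form, $\mc W$ is the Chern--Moser tensor acting on symmetric $2$-tensors, and $C_N>0$ depends only on $N$.
\end{theo}

\textsl{Remark}: the defining function is assumed smooth. The Bergman and Cheng--Yau metrics themselves are therefore covered only when their expansions contain no logarithmic term.\\

The mechanism is the following. The residue of the scattering operator at $N+m$ is a differential operator whose Heisenberg symbol vanishes on the first $m+1$ Landau levels. In constant curvature these levels are filled by true solutions, the $m$-fold divergences of holomorphic tensors. Curvature splits the levels into a sequence of small eigenvalues, and these produce resonances near $-m$. The picture resembles the splitting of Landau levels in \cite{BBR,Ch}. A difficulty here is that consecutive levels enter with opposite signs.

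Section 2 gives a normal form for $\rho$ and an identity for holomorphic tensors. Section 3 reduces the problem to the Landau levels, Section 4 contains the proofs of the theorems, and Section 5 the examples.

\section{Geometry of $(X,g)$, order of the metric}

The model is the Siegel domain $\{\rho_0>0\}$, where $\rho_0=w+\bar w-|z|^2$ and $(z,w)\in\cc^n\times\cc$. We give $z$ weight $1$ and $w$ weight $2$, and set $\mathfrak d_\eps(z,w)=(\eps z,\eps^2w)$. The vector fields
\[Z_\alpha=\pl_{z_\alpha}+\bar z_\alpha\pl_w,\qquad W=\pl_w\]
are orthogonal, with $|Z_\alpha|^2=\rho_0^{-1}$ and $|W|^2=\rho_0^{-2}$. The next lemma is a projective version of Bochner's coordinates.

\begin{lem}\label{normal}
The tensor $\rho E$ is smooth up to $M$. If $p<\infty$, then at each $y\in M$ there are centred holomorphic coordinates and a holomorphic function $h$, with $h(y)=0$, such that
\[e^{h+\bar h}\rho=\rho_0+\psi+(\textrm{terms of weight}>2p+2).\]
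Here $\psi$ is a real polynomial of weight $2p+2$. The components of $\Theta_y:=\pl^2\bar\pl^2\psi$ in the frame $(Z_\alpha,W)$ are polynomials in $\rho_0$, and $\Theta_y\neq0$ for some $y$.
\end{lem}
\textsl{Proof}: let $x\in\bar X$ be near $M$. The matrix $H=\left(\begin{smallmatrix}\rho&\rho_{\bar j}\\ \rho_i&\rho_{i\bar j}\end{smallmatrix}\right)$ at $x$ has signature $(1,N)$. Let $F=(F_0,\dots,F_N)$ be the holomorphic parts of the Taylor polynomials of $\rho,\rho_{\bar1},\dots,\rho_{\bar N}$ at $x$, of high degree. Taking a Schur complement in the matrix of Taylor coefficients gives
\[\rho=H^{-1}(F,\bar F)+\chi,\]
where, up to that degree, $\chi$ contains only monomials of bidegree $(\geq2,\geq2)$. The map $[F]$ is a local biholomorphism into $\mathbb P^N$. So for $x\in X$ the first term defines a metric with $E=0$, and
\[\rho E_{i\bar jk\bar l}=\chi_{ik\bar j\bar l}=\rho_{ik\bar j\bar l}-H^{-1}(\pl_i\pl_kF,\overline{\pl_j\pl_lF})\quad\textrm{at }x.\]
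This is smooth up to $M$. The functions $g^{i\bar j}/\rho$ and $g^{i\bar j}\rho_{\bar j}/\rho^2$ are, up to sign, entries of $H^{-1}$, so $|E|^2\in\rho^2C^\infty(\bar X)$. The same formula shows that for the family $\rho_0+\eta\psi$ the derivative of $E$ at $\eta=0$ is
\begin{equation}\label{Edot}
\dot E=\rho_0^{-1}\pl^2\bar\pl^2\psi .
\end{equation}

Now take $x=y\in M$, so that $F(y)$ is a null vector. Choose linear coordinates $\xi$ in which $H^{-1}=\xi_0\bar\xi_N+\xi_N\bar\xi_0-\sum_{\alpha=1}^n|\xi_\alpha|^2$ and $F(y)=(1,0,\dots,0)$. Put $e^{-h}=\xi_0(F)$, $z_\alpha=e^h\xi_\alpha(F)$ and $w=e^h\xi_N(F)$. Then $e^{h+\bar h}\rho-\rho_0$ again contains only monomials of bidegree $(\geq2,\geq2)$.

Suppose its lowest part $\psi\neq0$ has weight $q+2\leq2p+2$. Then $\Theta\neq0$, and by (\ref{Edot}) the pull-back of $E$ by $\mathfrak d_\eps$ is $\eps^q\rho_0^{-1}\Theta+O(\eps^{q+1})$. The bound $|E|\leq C\rho^p$ forces $q=2p$ and $|\rho_0^{-1}\Theta|\leq C\rho_0^p$ on the Siegel domain. Each component of $\Theta$ is thus a polynomial bounded on the level sets of $\rho_0$, hence a polynomial in $\rho_0$. If there is no such part we set $\psi=0$, and then $|E|=o(\rho^p)$ along the positive $w$-axis. This cannot happen at every $y$.
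\qed\\

Fix a unit vector $v\in\cc^n$, put $Z=\sum v_\alpha Z_\alpha$, and for $0\leq j,k\leq2$ let
\[e_{jk}:=\Theta(Z^jW^{2-j};\bar Z^k\bar W^{2-k}).\]
As $v$ varies, these functions determine $\Theta$. We call $\Theta$ \textsl{scalar} if $p$ is an integer and $\Theta=c\,\pl^2\bar\pl^2\rho_0^{p+1}$ for a constant $c$.

\begin{lem}\label{structure}
If $\frac52\leq p<\infty$, then $p$ is an integer and every $\Theta_y$ is scalar. Suppose $N=2$. If $p=1$, $\Theta_y$ is scalar. If $p=\frac32$, its only components are the constants $e_{21}=\bar e_{12}$. If $p=2$, it is the sum of a scalar tensor and of a tensor $\Theta'$ whose only components are constants $e_{20}=\bar e_{02}$.
\end{lem}
\textsl{Proof}: by homogeneity, $e_{jk}$ is a multiple of $\rho_0^{p-3+(j+k)/2}$. The flat derivative of $\bar Z$ along $Z$ is $\bar W$, that of $Z$ is $0$, and $Z\rho_0=0$, $W\rho_0=1$. The symmetry of $\pl^3\bar\pl^2\psi$ and of its conjugate therefore gives
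\[e_{jk}'=-k\,e_{j-1,k-1}\quad(j\geq1),\qquad e_{jk}'=-j\,e_{j-1,k-1}\quad(k\geq1).\]
For $(j,k)=(2,1)$ this yields $e_{10}=0$ and $e_{21}'=0$. Also $e_{20}'=0$. So $e_{21}=0$ unless $p=\frac32$, and $e_{20}=0$ unless $p=2$. The diagonal components vanish unless $p$ is an integer, and they are determined by $e_{22}$. If $p\geq3$ they are also determined by $e_{00}$, which does not depend on $v$. Finally, $\psi=\rho_0^{p+1}$ gives $e_{22}=2p(p+1)\rho_0^{p-1}$ and no off-diagonal component.
\qed\\

In weight $4$, $\psi$ is a polynomial of bidegree $(2,2)$ in $z$, and its trace-free part is a fixed multiple of $\mc W(y)$ \cite{CM}. So if $N\geq3$ and $M$ is not spherical, then $p=1$. If $N=2$ and $p>2$, then $M$ osculates the sphere through weight $6$ at every point, and is spherical \cite{CM}.\\

On symmetric tensors with upper holomorphic indices, let $(\delta A)^I=\nabla_iA^{iI}$, and let $\bar DA$ be the symmetrization of $\nabla^kA^I=g^{k\bar j}\nabla_{\bar j}A^I$. The formal adjoint of $\delta$ is $-\bar D$, and $\Delta=-\delta\bar D$ on functions. For $A$ of rank $l$, let $\mc E_lA$ be the symmetrization of
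\[E^{k}{}_{a}A^{ai_2\dots i_l}+(l-1)E^{ki_2}{}_{ab}A^{abi_3\dots i_l},\]
where $E^k{}_a$ is the Ricci contraction of $E$. Put $\la_m=-m(N+m)$. The case $m=1$ of the next identity is the classical one behind Matsushima's theorem.

\begin{lem}\label{bochner}
Let $U$ be a holomorphic symmetric tensor of rank $m$ near $M$, smooth up to $M$, and let $f_U:=U(\pl\rho,\dots,\pl\rho)|_M$. Then $u=\delta^mU$ lies in $\rho^{-m}C^\infty$, the restriction $\rho^mu|_M$ is a fixed nonzero multiple of $f_U$, and
\begin{equation}\label{boch}
(\Delta-\la_m)u=\sum_{l=1}^m\delta^l\mc E_l\delta^{m-l}U .
\end{equation}
If $E=0$, then $\bar D\delta U=(N+2m-1)U$ and $\bar Du=-\la_m\delta^{m-1}U$.
\end{lem}
\textsl{Proof}: the Christoffel symbols satisfy
\[\Gamma^k_{ij}+\rho^{-1}(\delta^k_i\rho_j+\delta^k_j\rho_i)=g^{k\bar l}(\rho^{-2}\rho_{ij}\rho_{\bar l}-\rho^{-1}\rho_{ij\bar l}),\]
and the right side is smooth. So for smooth $A$ of rank $l$,
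\[\delta(\rho^{-j}A)=-(j+N+2l-1)\rho^{-j-1}A(\pl\rho,\cdot)\mod\rho^{-j}C^\infty ,\]
which gives the first two assertions. Commuting covariant derivatives gives
\[\nabla^k(\delta A)^I=\nabla_i\nabla^kA^{iI}+(N+2l-1)A^{kI}-(\textrm{a term with symmetrization }\mc E_lA).\]
Apply this to $A=\delta^{m-l}U$, take the divergence in all indices, and sum over $l$. The sum telescopes, since the $\nabla_i$ commute and $\nabla^kU=0$. As $\sum_{l=1}^m(N+2l-1)=-\la_m$, we get (\ref{boch}). If $E=0$, the same identity gives the last assertions by induction.
\qed

\section{From the resolvent to the Landau levels}

\subsection{Heisenberg calculus}
Write $d{\rm vol}_g=\rho^{-N-1}(d\rho\,d\nu+O(\rho))$. The density $\nu$ is a constant multiple of $\theta\wedge(d\theta)^n$, where $\theta$ is the contact form given by $\rho$. On the Heisenberg group $\hh=\{\rho_0=0\}$ we use the coordinates $z$ and $t=\Im w$, and we set $\Delta_b=-\frac12\sum(Z_\alpha\bar Z_\alpha+\bar Z_\alpha Z_\alpha)$. The model Laplacian is
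\begin{equation}\label{model}
\Delta_0=-(\rho_0\pl_{\rho_0})^2+N\rho_0\pl_{\rho_0}-\tfrac14\rho_0^2\pl_t^2+\rho_0\Delta_b .
\end{equation}
On functions of frequency $e^{-i\tau t}$, $\Delta_b$ has the eigenvalues $(k+\frac n2)|\tau|$, $k\in\nn_0$, called Landau levels. For $\tau>0$, the levels $k\leq m$ are spanned by the functions $\bar z^\beta z^\alpha e^{-\tau w}$ with $|\beta|\leq m$.

Let $\Psi^q$ be the space of Heisenberg pseudodifferential operators of order $q$ on $M$. An operator $B\in\Psi^q$ has at each $y$ a left invariant homogeneous model $B^y$ on $\hh$. At $\tau=\pm1$ this model is given by an operator $\hat B_\pm(y)$, the symbol, on the Fock space $\bigoplus_k\mc V_k$. Here $\mc V_k\simeq{\rm Sym}^k\cc^n$ corresponds to the level $k$. We use the following facts \cite{BG,Po1}.

(H1) The symbol is multiplicative, and it vanishes if and only if $B\in\Psi^{q-1}$. Operators of order $0$ are bounded on $L^2$, and those of order $-q<0$ have singular values $O(j^{-q/2N})$. Call $B$ Rockland if its models and their adjoints are injective in all nontrivial irreducible representations; then $B$ has a parametrix in the calculus. The algebra $\Psi^0$ is stable under holomorphic functional calculus. The complex powers of a positive invertible Rockland differential operator form a holomorphic family in the calculus.

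(H2) Let $\mc S_0$ be the space of Schwartz functions on $\hh$ with all moments zero. In the coordinates of Lemma \ref{normal}, let $f_\eps$ be $\eps^{-N}f\circ\mathfrak d_\eps^{-1}$ times a fixed cutoff. Then $\eps^qBf_\eps-(B^yf)_\eps\to0$ in $L^2$ for $f\in\mc S_0$.

(H3) The Szeg\H o projection $\mc S$ is in $\Psi^0$. Its symbol is the projection on $\mc V_0$ for $\tau>0$, and zero for $\tau<0$ (see \cite{BS,Ta}).

Let $n(r;B)$ be the number of singular values of $B$ larger than $r$. We need an asymptotic formula of Birman--Solomyak type, which we obtain by the usual proof of Szeg\H o's limit theorem.

\begin{lem}\label{weyl}
Let $B\in\Psi^{-2p}$ have a symbol which acts on $\mc V_0\oplus\dots\oplus\mc V_m$ and vanishes on the other levels. With $\gamma=N/p$ and a constant $c_N>0$,
\[\lim_{r\to0}r^\gamma n(r;B)=c_N\int_M\big(\tr|\hat B_+|^\gamma+\tr|\hat B_-|^\gamma\big)d\nu .\]
\end{lem}
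\textsl{Proof}: let $\Delta_b$ and $T$ be the sub-Laplacian and the Reeb field of $M$, normalized to have models $\Delta_b$ and $\pl_t$. Set
\[F=\prod_{k=0}^m\big(\Delta_b^2+(k+\tfrac n2)^2T^2\big),\qquad L=(1+T^{4m+4}+F^*F)^{1/(4m+4)}\in\Psi^2 .\]
The symbol of $L$ is $1$ on the levels $k\leq m$. Let $C\in\Psi^0$ have its symbol supported on these levels. The function $\Tr(CL^{-\zeta})$ is meromorphic, and its first pole $\zeta=N$ is simple, with residue given by the noncommutative residue \cite{Po2}. Plancherel's formula and Ikehara's theorem (add a constant to make $C$ positive) give
\[R^{-N}\Tr\big(C1_{[0,R]}(L)\big)\to c_N\int_M(\tr\hat C_++\tr\hat C_-)d\nu .\]
Moreover $[C,L]\in\Psi^1$. By the Helffer--Sj\"ostrand formula, $\|[C,\chi(L/R)]\|=O(R^{-1/2})$ for $\chi\in C_c^\infty(0,\infty)$.

Take $C=BL^p$, and $\chi$ with $0\leq\chi(x)\leq x^{-p}$ and equality on $[\eta,1/\eta]$. The operator $B_R=C\chi(L/R)$ differs from $R^pB$ by an operator of rank $O(\eta^NR^N)$ and one of norm $O(\eta^p)$. Commuting the factors, we find for $j\geq1$
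\[R^{-N}\Tr(B_R^*B_R)^j\to c_N\sum_\pm\int_M\int_0^\infty\tr\big(\chi(x)|\hat B_\pm|\big)^{2j}Nx^{N-1}dx\,d\nu .\]
By polynomial approximation, these moments give the limiting distribution of the singular values of $B_R$. Count those larger than $1$ and let $\eta\to0$.
\qed

\subsection{Scattering operator}
We recall the results of \cite{EMM}, \cite[Th.~1.1]{GSB} and \cite{HPT}. For generic $\sigma$ with $\Re\sigma\geq N/2$ and $f\in C^\infty(M)$, there is a unique solution of $(\Delta-\sigma(N-\sigma))u=0$ of the form
\[u=\mc P(\sigma)f=\rho^{N-\sigma}F+\rho^\sigma G,\qquad F,G\in C^\infty(\bar X),\quad F|_M=f .\]
The scattering operator is $S(\sigma)f=G|_M$. It is a meromorphic family in $\Psi^{4\sigma-2N}$, equal to its transpose, real for real $\sigma$, and unitary on $\Re\sigma=N/2$. In $\Re\sigma>N/2$ it has simple poles where $2\sigma-N\in\nn$, and finite rank poles at the eigenvalues.

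Its model is the scattering operator of the Siegel domain. For $|\tau|=1$ and on the level $k$, the decaying solution for (\ref{model}) is $\rho_0^{n/2}W_{-k-n/2,\,\sigma-N/2}(\rho_0)$, with $W$ the Whittaker function. Hence the symbol of $S(\sigma)$ on $\mc V_k$ is
\[\frac{\Gamma(N-2\sigma)}{\Gamma(2\sigma-N)}\,\frac{\Gamma(k+\sigma)}{\Gamma(k+N-\sigma)} .\]

For $\varphi\in C_c^\infty(X)$ one has $R(\sigma)\varphi\in\rho^\sigma C^\infty(\bar X)$. If $b(\sigma)\varphi$ is its leading coefficient, Green's formula gives $\mc P(\sigma)=(2\sigma-N)b(\sigma)^t$. With $\sigma=N-s$,
\begin{equation}\label{RS}
R(s)=R(\sigma)-(2\sigma-N)\,b(\sigma)^tS(\sigma)^{-1}b(\sigma).
\end{equation}
Indeed, on the critical line both sides give the solution of $(\Delta-s(N-s))u=\varphi$ which lies in $\rho^sC^\infty(\bar X)$. The identity then continues analytically.

\subsection{Meromorphic equivalences}
Fix $m\in\nn_0$, and put $\zeta=s+m$, $a=N+2m$ and $\Lambda=(1+\Delta_b)^{1/2}$. Following \cite{Gu}, we normalize the scattering operator by setting
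\[A(\zeta):=\frac{\Gamma(N-2s)}{\Gamma(2s-N)}\Lambda^{2s-N}S(N-s)\Lambda^{2s-N}\in\Psi^0 .\]
This family is holomorphic near $\zeta=0$, and $A(\bar\zeta)=A(\zeta)^*$. Its symbol on $\mc V_k$ is
\begin{equation}\label{symbA}
(k+\tfrac n2)^{2s-N}\,\Gamma(k+N-s)/\Gamma(k+s),
\end{equation}
which tends to $1$ as $k\to\infty$. So $A$ is Rockland when $\Re s\leq N/2$ and $s\notin-\nn_0$. It is invertible at generic points of the critical line, so $A^{-1}$ is finite-meromorphic in that region \cite{GS}. With (\ref{RS}), this is the proof of Theorem \ref{emm} in the left half-plane.

\begin{lem}\label{equiv}
For small $\zeta\neq0$, the point $-m+\zeta$ is a resonance if and only if $A(\zeta)$ is not invertible. If $\zeta A(\zeta)^{-1}$ is finite-meromorphic near $0$, then so is $R(s)$ near $-m$.
\end{lem}
\textsl{Proof}: $R(\sigma)$ and $b(\sigma)$ are holomorphic near $\sigma=N+m$. The quotient of Gamma functions in the definition of $A$ has a simple zero at $\zeta=0$. So (\ref{RS}) gives everything except that a pole $\zeta\neq0$ of $A^{-1}$ is a pole of $R$. At such a pole, the leading coefficient of $S(\sigma)^{-1}$ is a finite sum $\sum f_i\otimes f_i'$, where each of the two families is linearly independent and consists of smooth functions. The corresponding coefficient of $R$ is a multiple of $\sum\mc P(\sigma)f_i\otimes\mc P(\sigma)f_i'$. It is nonzero because $\mc P(\sigma)$ is injective.
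\qed\\

We have $A_0:=A(0)=\Lambda^{-a}P\Lambda^{-a}$, where $P$ is a multiple of the residue of $S$ at $N+m$. By \cite{GZ,HPT}, $P$ is a real differential operator, the obstruction to the formal Poisson problem. That is, for each $f$ there is $u\in\rho^{-m}C^\infty$ with $\rho^mu|_M=f$ and
\begin{equation}\label{obst}
(\Delta-\la_m)u=c\,\rho^{N+m}Pf+O(\rho^{N+m+1}),
\end{equation}
where $c\neq0$ depends only on $N$ and $m$. The coefficient of $\rho^{N+m}$ is the same for all such $u$.

By (\ref{symbA}), the symbol of $A_0$ vanishes on the levels $k\leq m$ and is bounded away from $0$ on the others. So $0$ is isolated in the essential spectrum of $A_0$. Let $\Pi\in\Psi^0$ be the spectral projection of $A_0$ for a small interval around $0$. Its symbol is the projection on the levels $k\leq m$, and $K_0:=\Pi A_0\in\Psi^{-1}$.

For small $\zeta$, the compression of $A(\zeta)$ to $\ker\Pi$ is invertible. Its Schur complement on $\mc H:={\rm Ran}\,\Pi$ has the form $K_0+\zeta D_0(\zeta)$, with $D_0$ holomorphic and $D_0(0)=\Pi A'(0)\Pi$. The symbol of $D_0(0)$ on $\mc V_k$ is
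\begin{equation}\label{dk}
d_k=(-1)^{m-k}(m-k)!\,(k+N+m-1)!\,(k+\tfrac n2)^{-a}.
\end{equation}
Thus $D_0(0)$ is self-adjoint and Fredholm on $\mc H$. Let $G=|D_0(0)|^{-1/2}$ and $J={\rm sign}\,D_0(0)$, both extended by the identity on the finite dimensional kernel. Multiplying by $G$ on both sides, we arrive at the family
\begin{equation}\label{Q}
Q(\zeta)=K+\zeta D(\zeta),\qquad K=GK_0G,\qquad D(0)=J+\textrm{finite rank}.
\end{equation}
It is self-adjoint for real $\zeta$, and $J$ is an involution with symbol $(-1)^{m-k}$. The families $A$ and $Q$ fail to be invertible at the same small $\zeta\neq0$, with the same multiplicities. We call these points characteristic values.

\section{Proofs of the results}

\subsection{Metrics of infinite order}
For $m=0$, the argument below is close to the analysis of the critical CR GJMS operator in \cite{Ta}.

\begin{prop}\label{flat}
If $p=\infty$ or $m=0$, then $R(s)$ is finite-meromorphic near $-m$.
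\end{prop}
\textsl{Proof}: the right side of (\ref{boch}) is $O(\rho^\infty)$. So $Pf_U=0$ and $P\bar f_U=0$ for every $U$ as in Lemma \ref{bochner}. We show that these solutions fill the levels $k\leq m$.

By Grauert's solution of the Levi problem and Cartan's Theorem A on the Remmert reduction, there are finitely many holomorphic vector fields $Y_b$ near $\bar X$ which span $T^{1,0}$ along $M$. For $(1,0)$ fields $L_i=\sum v_i^bY_b$ along $M$ and a smooth CR function $F$, extended holomorphically to a collar, put
\[[L_1,\dots,L_k]F:=\sum v_1^{b_1}\cdots v_k^{b_k}\,Y_{b_1}\cdots Y_{b_k}F|_M .\]
On holomorphic functions, $L_1$ agrees with a field $\tilde L_1$ tangent to $M$, and
\[[L_1,\dots,L_k]=\tilde L_1[L_2,\dots,L_k]-\sum_{i\geq2}[L_2,\dots,L_i',\dots,L_k],\qquad L_i'=\sum(\tilde L_1v_i^b)Y_b .\]
Suppose that $j$ of the fields are tangent to $M$. By induction, $[L_1,\dots,L_k]$ is then a differential operator of Heisenberg order at most $j+2(k-j)$, whose symbol of that order maps $\mc V_0$ into the levels $\leq j$. If $j=k$, the component of this symbol in $\mc V_k$ is the product of the creation operators given by the $L_i$.

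Choose the $L_i$ among the fields $(Y_b\rho)Y_c-(Y_c\rho)Y_b$, which span $T^{1,0}M$. For $k\leq m$, the product of $[L_1,\dots,L_k]F$ with $m-k$ factors $Y_b\rho$ is of the form $f_U$. Let $\mc D$ be the resulting differential operator. By (H3), $B=\Lambda^a\mc D\mc S\Lambda^{-a-k}$ lies in $\Psi^0$, and its range lies in $\ker A_0$. Together with their complex conjugates, we get finitely many such operators $B_i$, and the ranges of their symbols span the levels $k\leq m$ for every $y$ and both signs of $\tau$.

Hence $A_0^2+\sum B_iB_i^*$ is Rockland, and therefore Fredholm. The $B_i^*$ vanish on $(\ker A_0)^\perp$, so $A_0$ has closed range and $K$ has finite rank. By \cite{GS}, $\zeta Q(\zeta)^{-1}=(D(\zeta)+K/\zeta)^{-1}$ is finite-meromorphic near $0$. So is $\zeta A(\zeta)^{-1}$, and Lemma \ref{equiv} applies.
\qed

\subsection{The symbol of $K$}
From now on $p<\infty$ and $m\geq1$. On the Siegel domain we use \textsl{test tensors}: holomorphic symmetric tensors of rank $m$ whose components are finite sums of functions $z^\alpha\int e^{-\tau w}\chi(\tau)d\tau$, with $\chi\in C_c^\infty(0,\infty)$. The corresponding $f_U$ lie in $\mc S_0$ and are dense in the levels $k\leq m$ for $\tau>0$.

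Let $\Res\int$ denote the coefficient of $\log(1/\eps)$ in the integral over $\{\rho>\eps\}$. Our integrands have Laurent expansions in $\rho$, so $\Res\int$ vanishes on divergences and we may integrate by parts. A dot denotes the derivative at $\eta=0$ along the family $\rho_0+\eta\psi$.

\begin{prop}\label{symbol}
$K\in\Psi^{-2p}$. Its symbol $\kappa_m(y):=\hat K_+(y)$ is a linear $U(n)$-equivariant function of $\Theta_y$, and $\hat K_-$ is the complex conjugate of $\hat K_+$. Up to a nonzero constant, $\kappa_m$ is obtained by multiplying on both sides, by the scalars $|d_k|^{-1/2}(k+\frac n2)^{-a/2}$ on $\mc V_k$, the matrix of the form
\begin{equation}\label{form}
\mc B_m(f_U,f_{U'}):=\Res\int(\dot\Delta u)\bar u'\,d{\rm vol}=\sum_{l=1}^m\Res\int(\delta^l\dot{\mc E}_l\delta^{m-l}U)\,\bar u'\,d{\rm vol}.
\end{equation}
Here $U,U'$ are test tensors, $u=\delta^mU$ and $u'=\delta^mU'$. Moreover $\kappa_m$ commutes with the symbol of $J$ if $2p$ is even, and anticommutes with it if $2p$ is odd.
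\end{prop}
\textsl{Proof}: we work in the coordinates of Lemma \ref{normal}. Replacing $\rho$ by $e^{h+\bar h}\rho$ multiplies $P$ on both sides by functions equal to $1$ at $y$, and we absorb these in the test functions. By (\ref{obst}), the coefficients of $P$ are smooth functions of a finite jet of $\rho$. After conjugation by $\mathfrak d_\eps$, the operator $\eps^{2a}P$ therefore has a Taylor expansion
\[P_0+\eps^{2p}\dot P+\eps^{2p+1}P_2+\cdots,\]
whose terms are differential operators with polynomial coefficients. They preserve $\mc S_0$. For $f=f_U$ and $f'=f_{U'}$ we have $P_0f=P_0f'=0$, so (H2) gives
\[\|A_0\Lambda^af_\eps\|=O(\eps^{2p-a}),\qquad\cjg Pf_\eps,f'_\eps\cjd=\eps^{2p-2a}\big(\cjg\dot Pf,f'\cjd+o(1)\big).\]
Since $A_0$ is invertible on $\ker\Pi$, it follows that
\[\cjg\Lambda^aK_0\Lambda^af_\eps,f'_\eps\cjd=\cjg Pf_\eps,f'_\eps\cjd+O(\eps^{4p-2a}).\]

Suppose $K_0\in\Psi^{-j}$. By (H2), the left side is $\eps^{j-2a}(\cjg K_0^y\Delta_b^{a/2}f,\Delta_b^{a/2}f'\cjd+o(1))$. The symbol of $K_0=\Pi K_0\Pi$ is supported on the levels $k\leq m$, and $K_0$ is real. So if $j<2p$, the symbol vanishes at every $y$. By induction $K_0\in\Psi^{-2p}$, and its symbol is given by the form $\cjg\dot Pf,f'\cjd$.

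To compute this form, let $u_\eta,u_\eta'$ be the solutions (\ref{obst}) for $\rho_0+\eta\psi$. Up to a constant, we may choose them equal to $u,u'$ at $\eta=0$. Then
\[c\cjg P_\eta f,f'\cjd=\Res\int\big((\Delta_\eta-\la_m)u_\eta\big)\bar u_\eta'\,d{\rm vol}_\eta .\]
Differentiate at $\eta=0$. Both $u$ and $u'$ are killed by $\Delta_0-\la_m$, so only the term containing $\dot\Delta$ survives integration by parts. The motion of the boundary changes $\dot\Delta$ by a commutator with $\Delta_0$, which does not contribute either. This gives the first expression in (\ref{form}). The same argument applies to any solutions in $\rho_0^{-m}C^\infty$ with the same leading coefficients as $u,u'$.

The second expression follows by differentiating (\ref{boch}) with $U$ fixed. With (\ref{Edot}), it shows that the form is linear and equivariant in $\Theta_y$. Finally, the map $z\mapsto-z$ multiplies $\Theta_y$ by $(-1)^{2p}$ and acts on $\mc V_k$ by $(-1)^k$.
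\qed

\begin{lem}\label{low}
Let $p<3$ and $\Theta\neq0$. If the Ricci contraction of $\Theta$ is nonzero, then $\kappa_1\neq0$. If it is zero, then $\kappa_2\neq0$. If $N=2$ and $p=\frac32$, then $\kappa_2\neq0$.
\end{lem}
\textsl{Proof}: integrating by parts in (\ref{form}) and using the last part of Lemma \ref{bochner}, we get
\begin{align*}
\mc B_1&=-(N+1)\Res\int\cjg\dot{\mc E}_1U,U'\cjd\,d{\rm vol},\\
\mc B_2&=(2N+4)\Res\int\Big((N+3)\cjg\dot{\mc E}_2U,U'\cjd-\cjg\dot{\mc E}_1\delta U,\delta U'\cjd\Big)d{\rm vol}.
\end{align*}
Consider $\mc B_1$ in the first case and $\mc B_2$ in the second. In flat coordinates the integrand is $\rho_0^{-L}\sum\vartheta_{I\bar J}U^I\overline{U'^J}$ times Lebesgue measure, with $L\geq N+1$. The $\vartheta_{I\bar J}$ are polynomials in $(\rho_0,z,\bar z)$, of degree at most $p-1<2$ in $\rho_0$, and not all zero. Suppose the form vanishes. By Plancherel's formula in $t$, for every $\tau>0$ the polynomial
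\[\Res_{\rho_0=0}\big(\rho_0^{-L}\vartheta_{I\bar J}e^{-\tau\rho_0}\big)\]
in $(z,\bar z)$ is orthogonal to all $z^\alpha\bar z^\beta e^{-\tau|z|^2}$, hence zero. Then $\rho_0^L$ divides every $\vartheta_{I\bar J}$, a contradiction.

Now let $N=2$, $p=\frac32$ and $\beta=e_{21}\neq0$. The only Ricci components of $\dot E$ are $\dot E(Z;\bar W)=\beta$ and its conjugate. At frequency $\tau=1$, take $U^{zw}=\frac12e^{-w}$ and $U'^{ww}=e^{-w}$, with the other components zero. Then $(\delta U)^z=-\frac12(1+5/\rho_0)e^{-w}$ and $\delta U'=-(1+5/\rho_0)e^{-w}W$. So $\mc B_2$ is a nonzero multiple of
\[\beta\,\Res_{x=0}\Big(\big(5x^{-2}-(1+5/x)^2\big)x^{-3}e^{-x}\Big)=\beta\big(-\tfrac{20}{24}+\tfrac{10}6-\tfrac12\big)=\tfrac13\beta .\]
\qed\\

For scalar $\Theta$ the symbol can be computed for all $m$. Put $j=m-k$ and $\alpha=-N-2m$. Let $\mu_l$ be the $j$-th diagonal entry of the $l$-th power of the Jacobi matrix of the Laguerre polynomials $L_j^{(\alpha)}$. This matrix has diagonal entries $2j+\alpha+1$, and the products of its opposite off-diagonal entries are $j(j+\alpha)$. So $\mu_l$ is a polynomial of degree at most $l$ in $(j,\alpha)$. For example,
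\[\mu_0=1,\quad\mu_1=2j+\alpha+1,\quad\mu_2=\mu_1^2+j(j+\alpha)+(j+1)(j+1+\alpha),\]
and $\mu_l=(\alpha+1)\cdots(\alpha+l)$ when $j=0$.

\begin{lem}\label{scalar}
If $\Theta=c\,\pl^2\bar\pl^2\rho_0^{p+1}$, then $\kappa_m$ acts on $\mc V_k$ as the scalar $C\,c\,(-1)^kq(m,k)$, where $C\neq0$ depends only on $N,m,p$ and
\[q(m,k)=\Big((p-1)m(N+m)-\tfrac12np(p-N)\Big)\mu_{p-1}+p\big(k+\tfrac n2\big)\mu_p .\]
This is a polynomial of degree at most $p+1$ in $(m,k)$, and
\begin{equation}\label{qmm}
q(m,m)=-(p+1)\,m\,(m+N-p)\prod_{i=1}^{p-1}(i-N-2m).
\end{equation}
\end{lem}
\textsl{Proof}: we may take $\psi=c\rho_0^{p+1}$. Write $x=\rho_0$. To first order in $\eta$, the metric is multiplied by $1+\eta cpx^p$ on the $Z_\alpha$ and by $1+\eta cp(1-p)x^p$ on $W$. Hence $\dot\Delta=-cpx^p(\Delta_0+px^2W\bar W)$, which preserves the levels. For $\tau=1$ and on the level $k\leq m$, the equation $\Delta_0v=\la_mv$ has the solution
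\[v=x^{-m}e^{-x/2}L_j^{(\alpha)}(x)/L_j^{(\alpha)}(0).\]
Here $W\bar W=\pl_x^2-\frac14$, so (\ref{model}) gives
\[\dot\Delta v=-cpx^p\big((1-p)\la_m+p(k+\tfrac n2)x+pn\,x\pl_x\big)v .\]
With $I_i=\Res\int x^{i-N-1}v^2dx$, an integration by parts yields
\[\Res\int(\dot\Delta v)v\,x^{-N-1}dx=cp\Big(\big((p-1)\la_m+\tfrac12np(p-N)\big)I_p-p(k+\tfrac n2)I_{p+1}\Big).\]

For $\alpha>0$, the integral $\int_0^\infty x^{\alpha+i-1}e^{-x}(L_j^{(\alpha)})^2dx$ equals $\Gamma(j+\alpha+1)/(j!\,\alpha)$ if $i=0$, and $\mu_{i-1}\Gamma(j+\alpha+1)/j!$ if $i\geq1$. Taking residues at $\alpha=-a$, we obtain
\[I_0=\frac{(-1)^{a-j}j!\,(a-j-1)!}{a\,((a-1)!)^2},\qquad I_i=\alpha\,\mu_{i-1}I_0\quad(i\geq1).\]
So the form on the level $k$ is $cp\,a\,q(m,k)I_0$. By (\ref{dk}), $I_0$ is $d_k(k+\frac n2)^a$ times a constant independent of $k$, and Proposition \ref{symbol} gives the result. Formula (\ref{qmm}) follows from $\mu_p=(\alpha+p)\mu_{p-1}$ at $j=0$.
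\qed

\subsection{Characteristic values}
Since $J$ is indefinite, a nonzero symbol does not by itself produce characteristic values. We use two criteria. The first combines the linearization of Gohberg, Kaashoek and Lay \cite{GKL} with Matsaev's theorem \cite{GK}: a compact quasinilpotent operator whose imaginary part is in the Schatten class $\mathfrak S_r$, $1<r<\infty$, is itself in $\mathfrak S_r$. Put $\gamma=N/p$.

\begin{lem}\label{count}
If $p<N$, then
\[\lim_{r\to0}r^\gamma\,\#\{\textrm{characteristic values with }r<|\zeta|<r_0\}=2c_N\int_M\tr|\kappa_m|^\gamma d\nu .\]
\end{lem}
\textsl{Proof}: take a small circle around $0$ on which $Q$ is invertible, and rescale it to the unit circle. We may assume that there is a finite rank operator $F$ such that $\tilde D=D+F$ is invertible on the closed disc. Let $\pi_-$ be the projection of $L^2(S^1;\mc H)$ on the negative Fourier modes. Define
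\[\mc N=\{u:\ u=\pi_-u,\ \pi_-(Qu)=0\},\qquad\mc Zu=\pi_-(\zeta u).\]
Then $\mc Z$ acts on $\mc N$. Its root vectors at $\zeta_0\neq0$ are the principal parts $u$ at $\zeta_0$ for which $Qu$ is holomorphic. So its nonzero eigenvalues are the characteristic values, with their multiplicities.

The function $\zeta Q^{-1}-\tilde D^{-1}=-Q^{-1}(K-\zeta F)\tilde D^{-1}$ is continuous on the circle, with compact values. Its Hankel operator is therefore compact. Since $\mc Zu=\pi_-\big((\zeta Q^{-1}-\tilde D^{-1})Qu\big)$, the operator $\mc Z$ is compact.

Let $\iota u\in\mc H$ be the coefficient of $\zeta^{-1}$ in $u\in\mc N$. Then $\iota^*\iota=1-\mc Z^*\mc Z$. The range of $\iota$ contains that of $\frac1{2\pi i}\oint Q^{-1}d\zeta$, which is $\tilde D(0)^{-1}$ plus a compact operator. So $\iota$ is Fredholm. The coefficient of $\zeta^{-1}$ in $Qu$ vanishes, which reads
\[\big(D(0)\iota+B\mc Z\big)\mc Z=-K\iota\]
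with $B$ bounded. The first factor is Fredholm, so the singular values of $\mc Z$ are $O(j^{-1/\gamma})$.

Choose $\gamma'\in(1,\gamma)$ so close to $\gamma$ that $\mc Z^2$, $\mc Z^*\mc Z$ and the operators in $\Psi^{-2p-1}$ belong to $\mathfrak S_{\gamma'}$. Let $\iota_0$ be the partial isometry in the polar decomposition of $\iota$. Then
\[\mc Z=-\iota_0^*JK\iota_0\mod\mathfrak S_{\gamma'}.\]
By Proposition \ref{symbol}, $JK$ or $iJK$ is self-adjoint modulo $\Psi^{-2p-1}$. Multiplying $\mc Z$ by $i$ if necessary, we have $\Im\mc Z\in\mathfrak S_{\gamma'}$.

Write $\mc Z=\mc Z_0+V$, where $\mc Z_0$ is the diagonal part of $\mc Z$ in a Schur system of its root vectors and $V$ is quasinilpotent. The diagonal of $\Im\mc Z$ is in $\ell^{\gamma'}$, so $\Im V\in\mathfrak S_{\gamma'}$. By Matsaev's theorem, $V\in\mathfrak S_{\gamma'}$. By Ky Fan's inequalities, $r^\gamma n(r;\mc Z_0)$ and $r^\gamma n(r;K)$ have the same limit. The singular values of $\mc Z_0$ are the moduli of the characteristic values, so Lemma \ref{weyl} concludes the proof.
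\qed\\

When $p$ is an integer, $\kappa_m$ splits as $\kappa^{\rm ev}\oplus\kappa^{\rm odd}$ according to the parity of the level.

\begin{lem}\label{flow}
If $p$ is an integer and $\int_M(\tr|\kappa^{\rm ev}|^\gamma-\tr|\kappa^{\rm odd}|^\gamma)d\nu\neq0$, then real characteristic values accumulate at $0$.
\end{lem}
\textsl{Proof}: consider the self-adjoint operators $B$ on $\mc H$ for which $B-J$ has essential norm less than $1$. Let $\spf(B)$ be the spectral flow along the segment from $J$ to $B$. It is nondecreasing in $B$, it changes by at most $l$ under a perturbation of rank $l$, and it is constant along paths of invertible operators in this convex set.

Let $K_\pm$ be the compressions of $K$ to $\ker(J\mp1)$. Then $K-K_+\oplus K_-\in\Psi^{-2p-1}$. So for fixed $\eta>0$ and real $\zeta\to0$, $Q(\zeta)/\zeta$ differs from $J+(K_+\oplus K_-)/\zeta$ by an operator of norm at most $\eta$ and one of rank $o(|\zeta|^{-\gamma})$.

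The spectral flow of $J+(K_+\oplus K_-)/\zeta\pm\eta$ is the number of eigenvalues of $K_-/\zeta$ above $1\mp\eta$, minus the number of eigenvalues of $K_+/\zeta$ below $-1\mp\eta$. Add the values at $\zeta$ and $-\zeta$, apply Lemma \ref{weyl} to $K_\pm$, and let $\eta\to0$. We obtain
\[|\zeta|^\gamma\Big(\spf\frac{Q(\zeta)}\zeta+\spf\frac{Q(-\zeta)}{-\zeta}\Big)\to(-1)^{m+1}2c_N\int_M\big(\tr|\kappa^{\rm ev}|^\gamma-\tr|\kappa^{\rm odd}|^\gamma\big)d\nu .\]
If $Q(\zeta)$ were invertible for all small real $\zeta\neq0$, both spectral flows would be eventually constant and the limit would be zero.
\qed\\

\textsl{Proof of Theorem \ref{main}}: Proposition \ref{flat} and Theorem \ref{emm} give the assertion at $0$ and the implication $(4)\Rightarrow(1)$. The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear. It remains to prove the accumulation statements for $p<\infty$. By Lemma \ref{equiv}, it suffices to find characteristic values. By Lemma \ref{structure} there are three cases.

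\textsl{Case $p<3$ and $p<N$.} By Lemma \ref{low}, $\kappa_1$ or $\kappa_2$ is not identically zero. Lemma \ref{count} gives accumulation at $-1$ or $-2$.

\textsl{Case $p=N=2$.} Here $\gamma=1$, and we take $m=2$. Decompose $\Theta_y$ into its scalar part, with coefficient $c$, and $\Theta'$. Lemma \ref{scalar} gives
\[q(2,0)=-24,\qquad q(2,1)=-36,\qquad q(2,2)=60 .\]
By $U(1)$-equivariance, $\Theta'$ contributes only to the entries between $\mc V_0$ and $\mc V_2$. Its Ricci contraction is zero, so by Lemma \ref{low} it does contribute when $\Theta'\neq0$. The trace norm of a matrix is at least that of its diagonal, so
\[\tr|\kappa^{\rm ev}|\geq84|Cc|,\qquad\tr|\kappa^{\rm odd}|=36|Cc| .\]
Hence $\tr|\kappa^{\rm ev}|>\tr|\kappa^{\rm odd}|$ wherever $\Theta_y\neq0$, and both vanish elsewhere. Lemma \ref{flow} gives accumulation at $-2$.

\textsl{Case $p\geq3$.} Every $\Theta_y$ is scalar. By Lemmas \ref{scalar} and \ref{flow}, it suffices to show that for large even $m$
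\[\sum_{k=0}^m(-1)^kt_m(k/m)\neq0,\qquad t_m(x):=m^{-(n-1)-\gamma(p+1)}\binom{mx+n-1}{n-1}|q(m,mx)|^\gamma .\]
The functions $t_m$ converge uniformly on $[0,1]$ to a continuous function $t\geq0$, and $t(1)>0$ by (\ref{qmm}). For even $m$ the sum equals
\[\frac{t_m(0)+t_m(1)}2+\frac12\sum_{k=0}^{m-1}(-1)^k\Big(t_m\big(\tfrac km\big)-t_m\big(\tfrac{k+1}m\big)\Big).\]
The increments in the last sum tend to $0$ uniformly. Off the zeros of $q$, the function $t_m''$ is $|q|^{\gamma-2}$ times a polynomial of bounded degree. So the increments form a bounded number of monotone runs, and their alternating sum tends to $0$. The whole sum therefore tends to $(t(0)+t(1))/2>0$.
\qed\\

\textsl{Proof of Theorem \ref{sph}}: suppose first that $N=2$. Then $p\leq2$, and the case $p=2$ has just been treated. If $p=1$, then $\kappa_2\not\equiv0$ because $q(2,2)=-12$. If $p=\frac32$, then $\kappa_2\not\equiv0$ by Lemma \ref{low}. In both cases Lemma \ref{count} applies.

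If $N\geq3$, then $p=1$ and $\mc W\not\equiv0$. The polynomials of bidegree $(2,2)$ in $z$ split into three inequivalent irreducible representations of $U(n)$. The trace-free one occurs exactly once in ${\rm End}(\mc V_0\oplus\mc V_1\oplus\mc V_2)$, inside ${\rm End}(\mc V_2)$. By Schur's lemma, the component of $\kappa_2(y)$ of this type is a universal multiple of $\mc W(y)$. By Lemma \ref{low}, the multiple is nonzero. So $\kappa_2\not\equiv0$, and Lemma \ref{count} gives the asymptotic formula with $\gamma=N$. If the Ricci contraction of $E$ is $o(\rho)$, then $\Theta_y$ is trace-free and $\kappa_2$ has no other component. This gives the value of $C$.
\qed

\section{Examples with accumulation of resonances}

Let $X\subset\cc^N$ be bounded, with $M$ connected and simply connected. If $M$ is spherical, its developing map is a CR diffeomorphism onto the sphere, which extends to a biholomorphism of $X$ onto the ball. So by Theorem \ref{sph}, if $R(s)$ is meromorphic near $-2$ for one metric of Bergman type, then $X$ is biholomorphic to the ball. For instance, the ellipsoid defined by
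\[\rho=1-|z|^2-\eps\,\Re z_1^2,\qquad0<\eps<1,\]
is not biholomorphic to the ball \cite{We}. Its resonances accumulate at $-2$, however small $\eps$ is.

In the next example the resonances can be computed directly, without Section 4. Let $L$ be a negative Hermitian line bundle over a compact K\"ahler manifold of dimension $n$, with K\"ahler form $i\pl\bar\pl\log|v|^2$ for $v\in L$. Let $X=\{|v|<1\}$ and $\rho=|v|^{-2}-1$. The metric $-\pl\bar\pl\log\rho$ extends smoothly across the zero section.

Take an eigensection of the Kodaira Laplacian of $L^{-\ell}$, with eigenvalue $\mu$, and view it as a function on the unit circle bundle. Multiply it by a function $u(x)$ of $x=(1-|v|^2)^{-1}\in[1,\infty)$. The eigenvalue equation becomes
\[-x^{-n}\big(x^{n+1}(x-1)u'\big)'+\frac{\ell^2}{4x(x-1)}u+\frac{\mu+n\ell/2}{x}u=s(N-s)u .\]
With $\beta=-\frac n2-\sqrt{(\ell-n)^2/4-\mu}$, the solution regular at the zero section is
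\[u=x^\beta(x-1)^{\ell/2}\,{}_2F_1\big(\beta+\tfrac\ell2+s,\ \beta+\tfrac\ell2+N-s;\ \ell+1;\ 1-x\big).\]
When the first parameter is $-j$ with $j\in\nn_0$, this solution lies in $\rho^sC^\infty(\bar X)$. If also $s<0$ and $2s\notin\mathbb Z$, its leading coefficient is a nonzero element of $\ker S(N-s)$, so $s$ is a resonance.

On a flat torus the eigenvalues are $\mu=k\ell$, $k\in\nn_0$. For $k\geq1$ and large $\ell$ we obtain the resonances
\[s=-j-\frac{\ell-n}2+\sqrt{\frac{(\ell-n)^2}4-k\ell}=-j-k-\frac{k(k+n)}\ell+O(\ell^{-2}).\]
They accumulate at every negative integer, although $M$ is spherical. Here $p=1$ and $\Theta$ is scalar, and Lemma \ref{scalar} gives $q(m,k)=-2k(k+n)$, in agreement with this expansion.

\end{document}
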